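\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\HH{\mathbb H}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\Prob{\mathbb P}
\def\cB{\mathcal B}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\eps{\varepsilon}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\title[Generic Points for Horospherical Flows]
{Generic Points for Horospherical Flows on Geometrically Infinite Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

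\begin{abstract}
We determine which individual horospheres equidistribute, and to which infinite measure, on hyperbolic manifolds which have pinched injectivity radius and are Gromov hyperbolic as metric spaces. The answer covers every ergodic measure above the critical exponent. For degenerate $3$-manifolds of bounded geometry it covers all measures. No symmetry is assumed. The main tool is a local limit estimate for the lengths of geodesic arcs, which is proved by inserting and deleting short loops and needs no Gromov hyperbolicity.
\end{abstract}
\maketitle
\tableofcontents

\part{Introduction and Statement of Main Results}
\section{Introduction}

This paper is about the distribution of single horospheres in hyperbolic manifolds of infinite volume. The locally finite invariant measures of the horospherical flow are known for a large class of such manifolds. We ask which orbits each of these measures describes.

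\subsection{Generic Points and Invariant Measures}\label{ss.setup}
Let $\HH$ be hyperbolic space of dimension $n\geq2$, let $\Gamma$ be a torsion-free discrete group of orientation preserving isometries, and let $M:=\Gamma\backslash\HH$. The distance functions of $\HH$ and $M$ are $d$ and $d_M$. We use the same letter for a point of $M$ and for a lift of it. Throughout the paper $M$ is non-compact and has {\em pinched injectivity radius}:
\begin{equation}\label{e.pinched}
0<\inf_M\inj\leq\sup_M\inj<\infty.
\end{equation}
Every infinite regular cover of a closed hyperbolic manifold, other than $\HH$, has this property.

Let $\pi:X\to M$ be the bundle of oriented orthonormal frames. The frame flow $a_t$ and the stable horospherical group $U=\{u_v:v\in\R^{n-1}\}$ act on $X$ on the right, and $u_va_t=a_tu_{e^{-t}v}$. For $n=2$, $U$ is the horocycle flow. Fix $x\in X$ and a compact convex set $\cB\subset\R^{n-1}$ with non-empty interior, such as a ball or $[0,1]^{n-1}$. Set
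$$
\mu_t(f):=\int_{e^t\cB}f(xu_v)\,dv,\qquad p_t:=\pi(xa_t).
$$
So $\mu_t$ is a large piece of the horosphere of $x$, and $(p_t)_{t\geq0}$ is the geodesic ray of $x$.

\begin{defi}
Let $m\neq0$ be a Radon measure on $X$, and let $t_k\to\infty$. We write $\mu_{t_k}\Rightarrow m$ if $\mu_{t_k}(f)/\mu_{t_k}(h)\to m(f)/m(h)$ for all $f,h\in C_c(X)$ with $m(h)\neq0$. Equivalently, $c_k\mu_{t_k}\to m$ vaguely for some $c_k>0$. The measure $m$ is {\em historical} for $x$ if this holds along some sequence. The point $x$ is {\em $m$-generic} if it holds along every sequence.
\end{defi}

An {\em eigenfunction with exponent} $s\geq\frac{n-1}2$ is a positive function $F$ on $M$ such that $\Delta F=s(s-n+1)F$. It is {\em minimal} if every smaller eigenfunction with the same exponent is a multiple of $F$. There is a unique measure $\nu$ on $\partial\HH$ such that
$$
F(z)=\int e^{s\beta_\xi(z)}d\nu(\xi),\qquad\beta_\xi(z):=\lim_{w\to\xi}[d(p_0,w)-d(z,w)].
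$$
Describe a frame by its base point $z$, its forward endpoint $\xi$, and a rotation $\theta$ about its first vector. Then $e^{s\beta_\xi(z)}d\nu(\xi)\,dz\,d\theta$ descends to a $U$-invariant Radon measure $m_F$ on $X$. It has full support, depends linearly on $F$, and satisfies
\begin{equation}\label{e.mF}
\pi_*m_F=F\,d\vol,\qquad m_F(Ea_j)=e^{(s-n+1)j}m_F(E)\quad(E\subset X,\ j\in\R).
\end{equation}
Haar measure corresponds to $F\equiv1$.

Let $P_s(p,q):=\sum_{\gamma\in\Gamma}e^{-sd(p,\gamma q)}$ be the Poincar\'e series, and let $\delta$ be its critical exponent. Under \eqref{e.pinched} we have $\delta\geq\frac{n-1}2$ (Corollary \ref{c.loops}). The measure classification problem is solved; see the Appendix for the precise reference.

\begin{thm}[Sarig \cite{Sa10}, Landesberg \& Lindenstrauss \cite{LL}]\label{t.measures}
Every $U$-invariant Radon measure on $X$ is an integral $\int m_F\,d\eta(F)$ over eigenfunctions with exponents at least $\delta$. The ergodic ones are the $m_F$ with $F$ minimal.
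\end{thm}

The ratio ergodic theorem describes almost every orbit of an ergodic measure. It gives no information on a given $x$.

\subsection{Main Results}
For $s>\delta$, choose a geodesic arc in $M$ from $p$ to $p_0$ at random, with probability proportional to $e^{-s\cdot\mathrm{length}}$. The mean and variance of its length are
$$
L_s(p):=-\partial_s\log P_s(p,p_0),\qquad V_s(p):=\partial_s^2\log P_s(p,p_0).
$$
The function $s\mapsto L_s(p)$ is continuous and strictly decreasing. The {\em tilt} of $x$ at time $t$ is
$$
s(t):=\begin{cases}
\delta&\text{if }L_s(p_t)<t\text{ for all }s>\delta,\\
\infty&\text{if }L_s(p_t)>t\text{ for all }s>\delta,\\
\text{the solution of }L_s(p_t)=t&\text{otherwise.}
\end{cases}
$$
Thus the tilt is the parameter for which a random arc from $p_t$ to $p_0$ is, on average, as long as the arc traced by $x$. When $\delta<s(t)<\infty$, let
$$
Z_t:=t^{-1/2}\,e^{ts(t)}P_{s(t)}(p_t,p_0).
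$$

\subsubsection{Gromov Hyperbolic Manifolds}
Suppose that the metric space $(M,d_M)$ is Gromov hyperbolic, with boundary $\partial M$. This holds for covers of closed manifolds with a word hyperbolic deck group, and for surfaces glued along a tree from pairs of pants in a compact family. By Ancona's theorem, the minimal eigenfunctions with exponent $s>\delta$ are the Martin kernels $F_{s,\zeta}$, $\zeta\in\partial M$. Write $m_{s,\zeta}$ for the corresponding ergodic measures. Our main result identifies their generic points.

\begin{thm}\label{t.main}
Suppose $M$ is Gromov hyperbolic. For $s>\delta$ and $\zeta\in\partial M$, the following are equivalent:
\begin{enumerate}[(a)]
\item $x$ is $m_{s,\zeta}$-generic;
\item $p_t\to\zeta$ and $s(t)\to s$;
\item $p_t\to\zeta$ and $L_s(p_t)/t\to1$.
\end{enumerate}
\end{thm}

In particular, genericity does not depend on $\cB$. The next result treats non-generic points, the critical exponent, and the size of the ergodic integrals.

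\begin{thm}\label{t.historical}
Suppose $M$ is Gromov hyperbolic.
\begin{enumerate}[(1)]
\item Every historical measure is either a multiple of some $m_{s,\zeta}$, or equals $m_F$ with $F$ of exponent $\delta$. The measure $m_{s,\zeta}$ is historical for $x$ iff $(s,\zeta)$ is a limit point of $(s(t),p_t)$ as $t\to\infty$.
\item Let $F$ have exponent $\delta$. If $x$ is $m_F$-generic, then $s(t)\to\delta$. The converse holds if $F$ is, up to scaling, the only eigenfunction with exponent $\delta$.
\item If $x$ is $m_{s,\zeta}$-generic, then $\mu_t(f)\asymp Z_t$ as $t\to\infty$, for every non-negative $f\in C_c(X)$ other than zero.
\end{enumerate}
\end{thm}

\subsubsection{Degenerate $3$-Manifolds}
In the following case the classification is complete.

\begin{cor}\label{c.3mfd}
Let $M$ be a non-compact orientable hyperbolic $3$-manifold with finitely generated fundamental group, injectivity radius bounded away from zero, and limit set $\partial\HH$. More generally, let $M$ satisfy \eqref{e.pinched} and be quasi-isometric to a finite union of rays with a common origin. Then $\delta=n-1$, $\partial M$ is the finite set of ends of $M$, and:
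\begin{enumerate}[(1)]
\item $x$ is generic for Haar measure iff $d_M(p_0,p_t)=o(t)$;
\item for $s>n-1$, $x$ is $m_{s,\zeta}$-generic iff $p_t$ exits the end $\zeta$ and $L_s(p_t)/t\to1$;
\item no other point is generic for any Radon measure.
\end{enumerate}
\end{cor}

\subsubsection{Arbitrary Manifolds with Pinched Injectivity Radius}
The results above come from the following theorem, which assumes nothing about the large scale geometry of $M$.

\begin{thm}\label{t.general}
Suppose $t_k\to\infty$ and $s_k:=s(t_k)\to s\in[\delta,\infty]$.
\begin{enumerate}[(1)]
\item If $s=\delta$, then every subsequence has a further subsequence along which $\mu_{t_k}\Rightarrow m_F$, for some $F$ with exponent $\delta$.
\item If $s=\infty$, then there is no $m$ such that $\mu_{t_k}\Rightarrow m$ along a subsequence.
\item If $\delta<s<\infty$ and $V_{s_k}(p_{t_k})=O(t_k)$, then $\{\mu_{t_k}/Z_{t_k}\}$ is vaguely precompact. Each limit point equals $m_F$ for an eigenfunction $F$ with exponent $s$ such that
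$$
F\leq C\overline F,\qquad\text{where }\ \overline F(q):=\limsup_{k\to\infty}\frac{P_{s_k}(p_{t_k},q)}{P_{s_k}(p_{t_k},p_0)}.
$$
In particular, if $\overline F\leq CF_0$ with $F_0$ minimal of exponent $s$, then $\mu_{t_k}\Rightarrow m_{F_0}$.
\end{enumerate}
\end{thm}

\noindent
{\bf Open Problems:} When there are several eigenfunctions with exponent $\delta$, our results do not say which of them is selected by an orbit with $s(t)\to\delta$. They also leave open what happens when the variance bound in part (3) fails, or when $M$ has arbitrarily thin parts.

\subsection{Historical Context}

\subsubsection{Generic Points}
In finite volume every unipotent orbit is generic for some probability measure, by Ratner's theorem \cite{Ra}. Equidistribution in geometrically finite manifolds of infinite volume was studied by Burger \cite{Bu}, Schapira \cite{Sc}, and Mohammadi \& Oh \cite{MO}.

Geometrically infinite manifolds can carry uncountably many ergodic measures \cite{BL}. Their classification is due to many authors, see \cite{Ba,Sa04,LS,Sa10,LL}. Without geometric hypotheses there can be other measures as well \cite{DFLM}. Much less is known about individual orbits. Sarig \& Schapira \cite{SS} characterized the generic points on $\Z^d$-covers of closed surfaces by the asymptotic cycle of the geodesic. Dolgopyat \& Sarig \cite[\S1.5]{DS} list these covers and the surfaces of finite genus as the only cases where the problem has been solved. Recent work on ergodic integrals \cite{CR} and on the classification of orbit closures \cite{FLM} also concerns abelian covers.

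Theorem \ref{t.main} allows non-amenable deck groups, manifolds with no symmetry, and any dimension. It does not contain the result of \cite{SS} for $d\geq2$, since those covers are not Gromov hyperbolic.

\subsubsection{The Infinite Staircase}
The model for Theorems \ref{t.main} and \ref{t.historical} is the work of Dolgopyat \& Sarig \cite{DS} on linear flows on the infinite staircase, in directions of bounded type. They show that a point is generic iff the solutions of a sequence of saddle point equations converge. They also exclude infinite limits by a local modification of paths. Both ideas are used here. Their proof rests on an inhomogeneous Markov chain and a local limit theorem for it. We have no Markov coding, and we take a different route.

\subsection{Heuristic Overview and Main Difficulties}
Up to constants, the mass which $\mu_t$ gives to the frames near a point $q$ is the number of geodesic arcs from $p_t$ to $q$ of length $t+O(1)$. For any $s>\delta$, this number is comparable to
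$$
e^{st}P_s(p_t,q)\cdot\Prob[\text{a random arc from $p_t$ to $q$ has length }t+O(1)].
$$
For $s=s(t)$ one expects the last factor to be of order $t^{-1/2}$. If so, every limit of $\mu_t$ is dominated by a Martin kernel, and minimality forces it to be a multiple of that kernel. So estimates up to constants are enough. Three difficulties remain.

\medskip\noindent
{\em 1. There is no transfer operator and no Fourier analysis.} Instead we move between arcs by inserting and deleting short loops. This gives a summation by parts formula, in which the role of a derivative is played by a weighted difference $\Phi$ between the numbers of available insertions and deletions. One move changes $\Phi$ by $O(1)$, so $\Phi$ is sub-Gaussian by Chatterjee's exchangeable pair argument \cite{Ch}. The upper and lower local estimates both follow from this. Smoothing by local changes of a path is an old device in ratio limit theorems \cite{Ke}. Short loops also drive the proofs in \cite{Sa10,LL}.

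\medskip\noindent
{\em 2. The lower estimate needs the variance to be $O(t)$.} We derive this from Ancona's inequality. This step and the identification of the Martin kernel are the places where Gromov hyperbolicity enters.

\medskip\noindent
{\em 3. The tilt may approach $\delta$ or $\infty$.} Near $\delta$ a weaker form of the local estimate suffices. Near $\infty$ the arcs are almost minimizing, so there are many more insertions than deletions. This rules out locally finite limits.

\subsection{Plan of the Paper}
Part 2 proves the local estimates. In Part 3, Section \ref{s.horo} proves Theorem \ref{t.general}, Section \ref{s.variance} proves the variance bound, and Section \ref{s.final} proves Theorems \ref{t.main} and \ref{t.historical} and Corollary \ref{c.3mfd}. The Appendix states the results (A1)--(A6) which we quote.

\part{Loop Insertion}
\section{Geometric Preparations}
The letters $C,c,R$ denote positive constants which may change from line to line. They depend only on $M$, $\cB$ and the parameters which are being held fixed. By \eqref{e.pinched}, a ball of given radius in $\HH$ contains boundedly many points of any $\Gamma$-orbit. We use this without mention. Let
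$$
N_r^\rho(p,q):=\#\{y\in\Gamma q:|d(p,y)-r|\leq\rho\},\qquad\exc(p,z,y):=d(p,z)+d(z,y)-d(p,y).
$$
We say that $z$ is {\em $K$-between} $p$ and $y$ if $\exc(p,z,y)\leq K$. Up to a change of $K$, this means that $z$ is within distance $K$ of the segment $[p,y]$.

\subsection{Short Loops in All Directions}\label{ss.limits}
A {\em geometric limit} is a limit of conjugates of $\Gamma$ in the Chabauty topology. Every sequence of conjugates has a convergent subsequence. Every geometric limit is discrete and torsion-free, and satisfies \eqref{e.pinched} with the same bounds. Its limit set is all of $\partial\HH$, because the injectivity radius is unbounded near any point of the domain of discontinuity. Therefore it is Zariski dense, and the pairs of fixed points of its loxodromic elements are dense in $\partial\HH\times\partial\HH$.

\begin{lem}\label{l.cone}
For every $b\geq1$ there is $D$ as follows. Let $z,y\in\HH$, and let $\cH$ be a closed half-space with $d(z,\cH)\leq b$. Then some $g\in\Gamma$ satisfies
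$$
d(z,gz)\leq D,\qquad gy\in\cH,\qquad d(z,gy)\geq d(z,y)+b.
$$
\end{lem}
\begin{proof}
Otherwise there are $(z_k,y_k,\cH_k)$ for which the statement fails with $D=k$. After shrinking $\cH_k$ and conjugating, we may assume that $z_k=z$ and $\cH_k=\cH$ are fixed, with $d(z,\cH)=b$, and that $\Gamma$ is replaced by a conjugate $\Gamma_k$. Let $\sigma_k$ be a ray from $z$ containing $y_k$. Let $\cH_k'$ be the half-space at distance $b$ from $z$ in the direction opposite to $\sigma_k$. Pass to a subsequence so that $\Gamma_k\to\Gamma'$, $\sigma_k\to\sigma$ and $\cH_k'\to\cH'$.

Choose a loxodromic element of $\Gamma'$ whose attracting and repelling points are interior to the ideal boundaries of $\cH$ and $\cH'$, respectively. A high power $g$ of it maps the closure of $\sigma$ in $\HH\cup\partial\HH$ into the interior of the closure of $\cH$, and $g^{-1}z$ is interior to $\cH'$. Take $g_k\in\Gamma_k$ with $g_k\to g$. For large $k$ we have $g_ky_k\in\cH$ and $g_k^{-1}z\in\cH_k'$. The second inclusion gives $d(z,g_ky_k)=d(g_k^{-1}z,y_k)\geq d(z,y_k)+b$. Since $d(z,g_kz)$ is bounded, this is a contradiction.
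\end{proof}

\begin{cor}\label{c.loops}
There are $D_0\geq2$ and $R_0$ with the following properties.
\begin{enumerate}[(1)]
\item For all $p,z,y\in\HH$ there is $g\in\Gamma$ such that $d(z,gz)\leq D_0$ and $d(p,gy)\geq d(p,z)+d(z,y)+2$. Both $z$ and $gz$ are then $D_0$-between $p$ and $gy$.
\item $N_r^\rho(p,q)\,N_{r'}^\rho(q,q)\leq C(\rho)N_{r+r'}^{2\rho+D_0}(p,q)$.
\item $\delta\geq\frac{n-1}2$, and $N_r^{R_0}(q,q)\geq c(\eps,q)e^{(\delta-\eps)r}$ for all $\eps>0$ and $r\geq0$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Apply the lemma with $b=3$ to the half-space which has $z$ on its boundary and faces away from $p$. The angle at $z$ between $p$ and $gy$ is at least $\pi/2$, so
$$
d(p,gy)\geq d(p,z)+d(z,gy)-\log2\geq d(p,z)+d(z,y)+2.
$$
The last assertion follows from the triangle inequality.

(2) The left side counts the pairs $z,y\in\Gamma q$ with $|d(p,z)-r|\leq\rho$ and $|d(z,y)-r'|\leq\rho$. Send such a pair to the point $gy$ given by (1). The point $z$ is near $[p,gy]$ and at distance about $r$ from $p$. So $gy$ determines $z$, and then $g$, up to boundedly many choices.

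(3) Apply (1) with $p=y=q$ and with $z$ ranging over the sphere of radius $r/2$ about $q$. As in (2), $gq$ determines $z$ up to a bounded distance. Hence $N_r^{D_0}(q,q)\geq ce^{(n-1)r/2}$ for all $r\geq0$, and $\delta\geq\frac{n-1}2$. By (A3) and the pigeonhole principle, for each $r$ there is $r'\in[0,r]$ with $N^1_{r'}(q,q)\geq c(\eps,q)e^{(\delta-\eps)r}$. Now use (2) and $N^{D_0}_{r-r'}(q,q)\geq1$.
\end{proof}

\subsection{Cross Differences}
\begin{lem}\label{l.cross}
For every $K$ there is $C$ as follows. Suppose that $d(z,w)\geq C$, that $z$ is $K$-between $z_i$ and $w$, and that $w$ is $K$-between $z$ and $w_j$ $(i,j=1,2)$. Then
$$
|d(z_1,w_1)-d(z_1,w_2)-d(z_2,w_1)+d(z_2,w_2)|\leq Ce^{-d(z,w)}.
$$
\end{lem}
\begin{proof}
A broken geodesic with a long middle piece and bounded excess at both corners has bounded total excess. So $d(z_i,w_j)\geq d(z_i,z)+d(z,w)+d(w,w_j)-K'$, with $K'=K'(K)$. Let
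$$
A_1:=e^{\frac12[d(z_1,w_1)+d(z_2,w_2)]},\quad A_2:=e^{\frac12[d(z_1,w_2)+d(z_2,w_1)]},\quad A_3:=e^{\frac12[d(z_1,z_2)+d(w_1,w_2)]}.
$$
Then $A_3\leq e^{K'-d(z,w)}\min(A_1,A_2)$, and $|A_1-A_2|\leq A_3$ by (A4). The quantity to be bounded is $2|\log(A_1/A_2)|\leq2A_3/\min(A_1,A_2)$.
\end{proof}

\section{Inserting and Deleting Loops}
Fix $p,q\in\HH$. A point $y\in\Gamma q$ represents a geodesic arc in $M$ from $p$ to $q$, of length $\ell(y):=d(p,y)$. If $g\in\Gamma$ moves some point near $[p,y]$ by a bounded amount, then $gy$ is obtained by splicing a short loop into this arc. We give such moves Lipschitz weights.

Let $\chi$ equal $1$ on $[0,D_0]$ and $0$ on $[D_0+1,\infty)$. Let $\varphi$ equal $0$ on $[-1,1]$ and $1$ outside $(-2,2)$. Extend both by linear interpolation. Define
$$
\omega(y,gy):=\varphi\bigl(\ell(gy)-\ell(y)\bigr)\int_\HH\chi\bigl(d(z,gz)\bigr)\,\chi\bigl(\exc(p,z,y)\bigr)\,\chi\bigl(\exc(p,gz,gy)\bigr)\,dz.
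$$
This defines $\omega$ on $\Gamma q\times\Gamma q$, since $\Gamma$ acts freely. A {\em move} is a pair $(y,y')$ with $\omega(y,y')>0$. For a bounded Lipschitz function $f$ on $\R$, let $\|f\|$ be the sum of its supremum norm and its Lipschitz constant, and let
$$
W_f(y):=\sum_{y'}\omega(y,y')f\bigl(\ell(y')-\ell(y)\bigr).
$$
Let $W^+(y)$ and $W^-(y)$ be the total weights of the moves from $y$ which increase and decrease $\ell$, respectively. Put $D_1:=2D_0+2$.

\begin{prop}\label{p.moves}
The following hold with $C$ independent of $p$ and $q$.
\begin{enumerate}[(1)]
\item $\omega$ is symmetric, and $1<|\ell(y')-\ell(y)|\leq D_1$ for every move.
\item $C^{-1}(\ell(y)+1)\leq W^+(y)\leq W^+(y)+W^-(y)\leq C(\ell(y)+1)$.
\item $|W_f(y')-W_f(y)|\leq C\|f\|$ for every move.
\item $W^-(y)\leq C(\ell(y)-d_M(p,q)+1)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Symmetry follows from the substitution $(z,g)\mapsto(gz,g^{-1})$. The bounds follow from the definition of $\varphi$ and the identity
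$$
\ell(gy)-\ell(y)=d(p,gz)-d(p,z)+\exc(p,z,y)-\exc(p,gz,gy).
$$

(2) The integrand vanishes unless $z$ lies in a bounded neighborhood of $[p,y]$, and for each $z$ only boundedly many $g$ contribute. This is the upper bound. If $z$ is within distance $1$ of $[p,y]$, then Corollary \ref{c.loops}(1) gives $g$ for which the integrand equals $1$ and $\ell(gy)\geq\ell(y)+2$. This is the lower bound.

(3) Write $W_f(y)=\sum_g\int\Theta(p,y,z,g)\,dz$. Here $\Theta$ equals $\chi(d(z,gz))$ times a function, with Lipschitz constant $O(\|f\|)$, of the three quantities
\begin{equation}\label{e.three}
\exc(p,z,y),\qquad\exc(p,gz,gy),\qquad d(p,gy)-d(p,y).
\end{equation}
Let $y'=hy$ and $p':=h^{-1}p$. Since $\omega(y,y')>0$, there is a point $w$ with $d(w,hw)\leq K$ which is $K$-between each of the pairs $(p,y)$, $(p,y')$ and $(p',y)$. Here and below $K$ is a constant, which we enlarge a bounded number of times. For a large constant $C_0$ let
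$$
Y^-:=\{z:d(p,z)\leq d(p,w)-C_0\},\qquad Y^+:=\{z:d(z,y)\leq d(w,y)-C_0\}.
$$
The sets $Y^-$ and $Y^+$ are disjoint. Every other $z$ with $\Theta(p,y,z,g)\neq0$ is within bounded distance of $w$. The same holds for $y'$, with $Y^-$ and $hY^+$. In the integral over $hY^+$ substitute $(z,g)\mapsto(hz,hgh^{-1})$. We obtain
\begin{align*}
W_f(y')-W_f(y)=O(\|f\|)&+\sum_g\int_{Y^-}[\Theta(p,y',z,g)-\Theta(p,y,z,g)]\,dz\\
&+\sum_g\int_{Y^+}[\Theta(p',y,z,g)-\Theta(p,y,z,g)]\,dz.
\end{align*}

Suppose $z\in Y^-$ and one of the two terms in the first integrand is non-zero. Then $z$ is $K$-between $w$ and each of $p,g^{-1}p,z$, and $w$ is $K$-between $z$ and each of $y,y'$. Replacing $y$ by $y'$ changes each quantity in \eqref{e.three} by a cross difference with $z_i\in\{p,g^{-1}p,z\}$ and $w_j\in\{y,y'\}$. By Lemma \ref{l.cross}, the integrand is $O(\|f\|e^{-d(z,w)})$.

Suppose $z\in Y^+$ and one of the two terms in the second integrand is non-zero. Then $w$ is $K$-between $z$ and each of $p,p'$, and $z$ is $K$-between $w$ and each of $z,y,gz,gy$. Replacing $p$ by $p'$ changes each quantity in \eqref{e.three} by a cross difference of these points. So the same bound holds.

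Both integrands are supported in a bounded neighborhood of $[p,w]\cup[w,y]$. Hence both sums are $O(\|f\|)$.

(4) By (1), $W^-=W_f$ for a fixed Lipschitz function $f$. By (3), one move changes $W^-$ by at most $C$. So if $W^-(y)>kC$, we can make $k+1$ successive moves starting from $y$, each of which reduces $\ell$ by more than $1$. But $\ell\geq d_M(p,q)$ on $\Gamma q$.
\end{proof}

\section{Local Estimates for the Length}
Fix $S>0$. In this section the constants may depend on $S$, but not on $p$, $q$, $s\in[0,S]$ or $t$, which is assumed to be large. Suppose that $\Omega:=\{y\in\Gamma q:\ell(y)\leq5t\}$ is non-empty. Let $\Prob$ be the probability measure on $\Omega$ proportional to $e^{-s\ell}$. We abbreviate $\Prob[a<\ell\leq b]$ to $\Prob(a,b]$, and similarly for closed intervals.

\begin{prop}\label{p.local}\
\begin{enumerate}[(1)]
\item $\Prob(r-1,r]\leq C/\sqrt t$ for $t/2\leq r\leq2t$.
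\item For every $K\geq1$ there are $c,t_1>0$ as follows. If $t\geq t_1$ and $\Prob[t-K\sqrt t,\,t+K\sqrt t]\geq1/K$, then $\Prob(t-D_1,t]\geq c/\sqrt t$.
\item Consider a sequence of data $(p,q,s,t)$ such that $t\to\infty$ and $\log\Prob[t-R,t+R]=o(t)$ for a fixed $R$. Then for each $j\in\Z$, eventually $\Prob(t+j-1,t+j]\leq C\,\Prob(t-D_1,t]$. The constant $C$ does not depend on $j$.
\end{enumerate}
\end{prop}
\begin{proof}
{\em Step 1: Summation by parts.} Let $\kappa:\R\to[0,1]$ be a Lipschitz function, equal to $1$ on $(-\infty,6]$ and to $0$ on $[8,\infty)$. Define
\begin{align*}
\widehat\omega(y,y')&:=\omega(y,y')\,e^{-s(\ell(y')-\ell(y))/2}\,\kappa\Bigl(\frac{\ell(y)+\ell(y')}t\Bigr),\\
\Phi(y)&:=\sum_{y'}\widehat\omega(y,y')\sgn\bigl(\ell(y')-\ell(y)\bigr).
\end{align*}
Moves with $\widehat\omega>0$ stay in $\Omega$, and $\Prob(y)\widehat\omega(y,y')$ is symmetric. Pairing each move with its reverse, we get for every function $h$ on $\Omega$
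\begin{equation}\label{e.parts}
\E[h\Phi]=\sum_{\ell(y)<\ell(y')}\Prob(y)\,\widehat\omega(y,y')\,[h(y)-h(y')].
\end{equation}

\smallskip\noindent
{\em Step 2: Concentration of $\Phi$.} By Proposition \ref{p.moves}(2), $|\Phi(y)|\leq\sum_{y'}\widehat\omega(y,y')\leq Ct$ on $\Omega$. We can write $\Phi(y)=W_{f_r}(y)$ with $r=\ell(y)$, where $\|f_r\|\leq C$ and $\sup|f_r-f_{r'}|\leq C|r-r'|/t$. By Proposition \ref{p.moves}(1)--(3), one move changes $\Phi$ by at most $C$.

Take $h=e^{\theta\Phi}$ in \eqref{e.parts}. For $|\theta|\leq1$ this gives $|\frac d{d\theta}\E e^{\theta\Phi}|\leq Ct|\theta|\,\E e^{\theta\Phi}$, whence
$$
\log\E e^{\theta\Phi}\leq Ct\theta^2.
$$
For $|\theta|>1$ the same bound follows from $|\Phi|\leq Ct$. If $A$ is an event of positive probability, then Jensen's inequality gives $\theta\,\E[\Phi|A]\leq\log(1/\Prob(A))+Ct\theta^2$ for all $\theta\in\R$. Optimizing over $\theta$,
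\begin{equation}\label{e.Psi}
|\E[\Phi1_A]|\leq C\sqrt t\;\Psi(\Prob(A)),\qquad\Psi(u):=u\sqrt{\log(e/u)}.
\end{equation}
The function $\Psi$ is increasing on $[0,1]$, with $\Psi(0)=0$ and $\int_0^1du/\Psi(u)=\infty$.

\smallskip\noindent
{\em Step 3: The flux, and part (1).} Let $J(r):=\E[\Phi1_{\{\ell\leq r\}}]$. By \eqref{e.parts},
$$
J(r)=\sum_{\ell(y)\leq r<\ell(y')}\Prob(y)\,\widehat\omega(y,y').
$$
Suppose $t/2\leq r\leq2t$. Then $\kappa=1$ in this sum. Only those $y$ with $\ell(y)>r-D_1$ contribute. If $r-1<\ell(y)\leq r$, then every move from $y$ which increases $\ell$ contributes. By Proposition \ref{p.moves}(2),
\begin{equation}\label{e.flux}
ct\,\Prob(r-1,r]\leq J(r)\leq Ct\,\Prob(r-D_1,r].
\end{equation}
By \eqref{e.Psi},
\begin{equation}\label{e.flux2}
J(r)\leq C\sqrt t,\qquad|J(r')-J(r)|\leq C\sqrt t\;\Psi\bigl(\Prob(r,r']\bigr)\quad(r<r').
\end{equation}
Part (1) follows.

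\smallskip\noindent
{\em Step 4: Part (2).} If it fails, then there is a sequence of data satisfying the hypothesis, with $t\to\infty$ and, by \eqref{e.flux}, $J(t)=o(\sqrt t)$. Let $Y_t(\tau):=\Prob[t-\tau\sqrt t,\,t+\tau\sqrt t]$ for $0\leq\tau\leq K$. If $|r-t|\leq\tau\sqrt t$, then \eqref{e.flux} and \eqref{e.flux2} give
$$
\Prob(r-1,r]\leq\frac C{\sqrt t}\bigl[\Psi(Y_t(\tau))+o(1)\bigr].
$$
Sum this over unit intervals, and use part (1) for the intervals at the ends. For $\tau_1<\tau_2$ we get
$$
Y_t(\tau_2)-Y_t(\tau_1)\leq C(\tau_2-\tau_1)\Psi(Y_t(\tau_2))+o(1).
$$
Also $Y_t(0)=o(1)$ by part (1). The functions $Y_t$ are non-decreasing, so a subsequence converges pointwise to a function $Y$. This function is Lipschitz, $Y(0)=0$, and $Y'\leq C\Psi(Y)$ almost everywhere. Since $\int_0^1du/\Psi=\infty$, it follows that $Y\equiv0$. But $Y(K)\geq1/K$.

\smallskip\noindent
{\em Step 5: Part (3).} Fix an integer $k>R+|j|+1$, and let $J^*:=\max\{J(t+i):i\in\Z,\ |i|\leq k\}$. By \eqref{e.flux}, $\Prob(t-k,t+k]\leq u:=CkJ^*/t$. We have $u\to0$ by \eqref{e.flux2}, and $\log(1/u)=o(t)$ by hypothesis. So, by \eqref{e.flux2},
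$$
J^*-J(t)\leq C\sqrt t\,\Psi(u)\leq CkJ^*\sqrt{\log(e/u)/t}=o(J^*).
$$
Thus eventually $J(t+j)\leq2J(t)$. Now apply \eqref{e.flux}.
\end{proof}

\part{Proofs of the Main Results}
\section{From Arcs to Horospheres}\label{s.horo}
Use the upper half-space model $\R^{n-1}\times(0,\infty)$, normalized so that $xu_va_t$ lifts to a frame based at $(v,e^t)$. In particular $p_t=(0,e^t)$. For a Borel set $Q\subset\R^{n-1}$ let $\mu_Q(f):=\int_Qf(xu_v)\,dv$. Let $E_\rho(q)$ be the compact set of frames based within distance $\rho$ of $q\in M$.

\subsection{Preliminary Estimates}
\begin{lem}\label{l.count}
For all $A,\rho\geq1$ there are $C,R$ as follows. Suppose $Q\subset B(v_0,Ae^t)$ contains a ball of radius $e^t/A$, and let $p:=(v_0,e^t)$. Then for all $q\in M$ and $j\geq-t$,
\begin{align}
e^{(n-1)j}\mu_Q(E_\rho(q)a_j)&\leq CN^R_{t+j}(p,q),\label{e.upper}\\
N^\rho_{t+j}(p,q)&\leq Ce^{(n-1)j}\mu_Q(E_R(q)a_j).\label{e.lower}
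\end{align}
In particular this holds for $\mu_Q=\mu_t$ and $p=p_t$.
\end{lem}
\begin{proof}
Note that $xu_v\in E_\rho(q)a_j$ iff $(v,e^{-j})$ is within distance $\rho$ of $\Gamma q$. By the distance formula,
\begin{equation}\label{e.dist}
d(p,(v,h))=t-\log h+O(1)\qquad\text{if }|v-v_0|\leq Ae^t\text{ and }h\leq e^t.
\end{equation}
Each $y\in\Gamma q$ is within distance $\rho$ of $(v,e^{-j})$ for a set of $v$ of measure at most $Ce^{-(n-1)j}$. If this set meets $Q$, then $d(p,y)=t+j+O(1)$. This proves \eqref{e.upper}.

Suppose $B(v_1,e^t/A)\subset Q$. The Euclidean half-ball $\cH$ with center $(v_1,0)$ and radius $e^t/(2A)$ is a half-space at bounded distance from $p$. Apply Lemma \ref{l.cone}, with $z=p$, to each $y$ counted by $N^\rho_{t+j}(p,q)$. We get points $gy=(v',h')\in\cH$, each of them boundedly many times. By \eqref{e.dist}, $h'\asymp e^{-j}$. The ball $B(v',e^{-j}/(2A))$ is contained in $Q$, and for $v$ in this ball $(v,e^{-j})$ is within bounded distance of $gy$. These balls have bounded overlap. This proves \eqref{e.lower}.
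\end{proof}

\begin{lem}\label{l.invariant}
Every historical measure is $U$-invariant.
\end{lem}
\begin{proof}
Let $Q:=e^t\cB$, and let $Q_b$ be the $b$-neighborhood of $\partial Q$. If $\supp f\subset E_\rho(p_0)$ and $|w|<b$, then
$$
|\mu_t(f(\cdot\,u_w))-\mu_t(f)|\leq\|f\|_\infty\,\mu_{Q_b}(E_\rho(p_0)).
$$
So it is enough to show that for all $b,\rho\geq1$ there are $C,R$ such that, for large $t$,
\begin{equation}\label{e.layer}
\mu_{Q_b}(E_\rho(p_0))\leq\frac Ct\,\mu_t(E_R(p_0)).
\end{equation}

By convexity there is $A\geq4$ such that, for every $v\in\partial Q$ and $0<h\leq e^t$, the set $Q\cap B(v,h/2)$ contains a ball of radius $2h/A$. Let $B_v$ be the concentric ball of radius $h/A$. It lies in the shell $\Sigma_h$ of points of $Q$ at distance between $h/A$ and $h/2$ from $\partial Q$.

Suppose $b\leq h\leq e^t$. Apply \eqref{e.upper} to $B(v,2h)$ and then \eqref{e.lower} to $B_v$, both with $p=(v,h)$ and $j=0$. This gives $\mu_{B(v,2h)}(E_\rho(p_0))\leq C\mu_{B_v}(E_R(p_0))$. Let $v$ range over a maximal $h$-separated subset of $\partial Q$. The balls $B(v,2h)$ cover $Q_b$, and the balls $B_v$ are disjoint. So
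$$
\mu_{Q_b}(E_\rho(p_0))\leq C\mu_{\Sigma_h}(E_R(p_0)).
$$
The shells with $h=A^k$ are disjoint, and at least $ct$ of these values of $h$ lie in $[b,e^t]$. Summing over them gives \eqref{e.layer}.
\end{proof}

\begin{lem}\label{l.identify}
Suppose $t_k\to\infty$, and suppose there are $z_k>0$, $s\geq\delta$ and $H:M\to(0,\infty)$ such that for all $q\in M$ and $j\in\Z$,
$$
\liminf_{k\to\infty}\frac{N^{D_1}_{t_k}(p_{t_k},p_0)}{z_k}>0,\qquad\limsup_{k\to\infty}\frac{N^1_{t_k+j}(p_{t_k},q)}{z_k}\leq e^{sj}H(q).
$$
Then $\{\mu_{t_k}/z_k\}$ is vaguely precompact. Each limit point equals $m_F$ for an eigenfunction $F\leq CH$ with exponent $s$.
\end{lem}
\begin{proof}
Precompactness follows from \eqref{e.upper}. Every limit point $m$ is non-zero by \eqref{e.lower}. By Lemma \ref{l.invariant} and Theorem \ref{t.measures}, $m=\int m_{F'}\,d\eta(F')$. Let $s(F')$ be the exponent of $F'$. Apply \eqref{e.upper} to the interior of $E_1(q)$ and use \eqref{e.mF}. We get
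$$
\int e^{s(F')j}\Bigl(\int_{B(q,1)}F'\,d\vol\Bigr)d\eta(F')\leq Ce^{sj}H(q)\qquad(j\in\Z).
$$
Letting $j\to\pm\infty$ shows that $s(F')=s$ for $\eta$-a.e.\ $F'$. So $m=m_F$, where $F:=\int F'd\eta$ has exponent $s$. The Poisson representation gives $|\nabla\log F|\leq s$, and unit balls in $M$ have volume bounded below. So the case $j=0$ yields $F\leq CH$.
\end{proof}

\subsection{Proof of Theorem \ref{t.general}}
We write $t:=t_k$ and $p:=p_{t_k}$.

\medskip\noindent
{\bf Part (3): Intermediate Tilt.} We check the hypotheses of Lemma \ref{l.identify} with $z_k=Z_t$. Apply Proposition \ref{p.local} with parameter $s_k$. The normalizing constant of $\Prob$ is at most $P_{s_k}(p,q)$. So by part (1) of that proposition, for fixed $q,j$ and large $k$,
$$
N^1_{t+j}(p,q)\leq Ct^{-1/2}e^{s_k(t+j)}P_{s_k}(p,q)=CZ_t\,e^{s_kj}\frac{P_{s_k}(p,q)}{P_{s_k}(p,p_0)}.
$$
The last fraction lies between $e^{-s_kd_M(p_0,q)}$ and $e^{s_kd_M(p_0,q)}$. This is the second hypothesis, with $H=C\overline F$.

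For $q=p_0$, the length of a random arc has mean $t$ and variance $O(t)$. By Chebyshev's inequality there is $K$ such that the arcs with $|\ell-t|\leq K\sqrt t$ contribute at least half of $P_{s_k}(p,p_0)$. So Proposition \ref{p.local}(2) applies, and gives $N_t^{D_1}(p,p_0)\geq cZ_t$. This is the first hypothesis.

Finally, if $\overline F\leq CF_0$ with $F_0$ minimal, then every limit point is a positive multiple of $m_{F_0}$. Hence $\mu_{t_k}\Rightarrow m_{F_0}$.

\medskip\noindent
{\bf Part (1): Critical Tilt.} Fix $\eps\in(0,1)$ and let $\sigma:=\delta+\eps$. For large $k$ we have $L_\sigma(p)\leq t$. By Markov's inequality, the arcs of length at most $t+1$ contribute at least $P_\sigma(p,p_0)/(t+1)$ to $P_\sigma(p,p_0)$. So there is $r\in[0,t]$ such that $N_r^1(p,p_0)\geq ct^{-2}e^{\sigma r}P_\sigma(p,p_0)$. Append loops of length about $t-r$, using Corollary \ref{c.loops}(2),(3). With $R$ independent of $\eps$, we get
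$$
N_t^R(p,p_0)\geq c(\eps)\,t^{-2}e^{-2\eps t}\,e^{\sigma t}P_\sigma(p,p_0).
$$
Thus the measure $\Prob$ with parameter $\sigma$ and $q=p_0$ satisfies $\Prob[t-R,t+R]\geq c(\eps)t^{-2}e^{-2\eps t}$.

Now let $\sigma=\sigma_k$ decrease to $\delta$ slowly enough that $\log\Prob[t-R,t+R]=o(t)$. Let $z_k:=N_t^{D_1}(p,p_0)$. By Proposition \ref{p.local}(3), $z_k$ is eventually positive, and
$$
\limsup_{k\to\infty}N^1_{t+j}(p,p_0)/z_k\leq Ce^{\delta j}\qquad(j\in\Z).
$$
Since $N_r^1(p,q)\leq N_r^{1+d_M(p_0,q)}(p,p_0)$, the same bound holds for every $q$, with a constant depending on $q$. Lemma \ref{l.identify} applies with $s=\delta$.

\medskip\noindent
{\bf Part (2): Infinite Tilt.} The function $\sigma\mapsto\log P_\sigma(p,p_0)$ is convex, and $P_\sigma(p,p_0)\geq e^{-\sigma d_M(p,p_0)}$. Therefore
\begin{equation}\label{e.mean}
L_\sigma(p)\leq\frac{\log P_{\sigma'}(p,p_0)+\sigma d_M(p,p_0)}{\sigma-\sigma'}\qquad(\delta<\sigma'<\sigma).
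\end{equation}
A ball of radius $r$ contains at most $Ce^{(n-1)r}$ points of an orbit, so $P_n\leq C$. For each fixed $\sigma>n$ we eventually have $L_\sigma(p)\geq t$. Take $\sigma'=n$ in \eqref{e.mean} and let $\sigma\to\infty$. Since $d_M(p,p_0)\leq t$, we find that $d_M(p,p_0)=t-o(t)$.

Fix $\rho\geq1$. The symmetry of $\omega$ and Proposition \ref{p.moves}(1),(2),(4) give, for large $k$,
$$
ct\,N_t^\rho(p,p_0)\leq\sum_{|\ell(y)-t|\leq\rho}W^+(y)\leq\sum_{|\ell(y')-t|\leq\rho+D_1}W^-(y')\leq o(t)\,N_t^{\rho+D_1}(p,p_0).
$$
Suppose that $c_k\mu_{t_k}$ converges vaguely to a Radon measure $m$ along a subsequence. By \eqref{e.lower}, $c_kN_t^\rho(p,p_0)$ is bounded along this subsequence for every $\rho$. By the last display it tends to zero for every $\rho$. By \eqref{e.upper}, $m=0$.\qed

\section{The Variance on Gromov Hyperbolic Manifolds}\label{s.variance}
In this section $M$ is Gromov hyperbolic, balls and geodesics are taken in $M$, and geodesics are minimizing. The parameter $s$ ranges over a compact interval $I\subset(\delta,\infty)$, and constants may depend on $I$. We prove:

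\begin{prop}\label{p.variance}
$V_s(p)\leq C(1+d_M(p,p_0))$ for all $p\in M$ and $s\in I$.
\end{prop}

\subsection{Green Functions}\label{ss.green}
Let $\lambda:=s(s-n+1)$ and $\cL:=\lambda-\Delta$. By (A2), $\cL$ has a bounded inverse $G$ on $L^2(M)$. Its kernel $G(p,q)$ is the sum over $\Gamma$ of the Green function of $\cL$ on $\HH$, which is comparable to $e^{-sr}$ at distances $r$ bounded away from zero. So $G(p,q)\asymp P_s(p,q)$ when $d_M(p,q)\geq1$.

Let $\phi_q\geq0$ be a smooth radial bump function of fixed shape, supported in an embedded ball of radius less than $1$ about $q$. Then $G\phi_q\asymp P_s(\cdot,q)$ on all of $M$, and $\|G\phi_q\|_2\leq C$. Since $\log P_s$ is $s$-Lipschitz in each variable, we get $P_s\leq C$. Applying this to a slightly smaller $s$ gives exponential decay. So for some $\kappa>0$,
\begin{equation}\label{e.green}
\int_MP_s(q,w)^2\,dw\leq C,\qquad P_s(p,q)\leq Ce^{-\kappa d_M(p,q)}.
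\end{equation}
In particular $P_s(q,q)\asymp1$. Ancona's inequality (A5) now takes the form
\begin{equation}\label{e.ancona}
P_s(p,q)\asymp P_s(p,z)P_s(z,q)\quad\text{if $z$ is within bounded distance of a geodesic }[p,q].
\end{equation}

Fix $z,z'\in M$ with $d_M(z,z')\leq1$. Let $y_i$ be the point at distance $i$ from $z$ on a geodesic $[z,p_0]$. Define
$$
\iota(w):=\tfrac12\bigl[d_M(z,w)+d_M(z,p_0)-d_M(w,p_0)\bigr],\qquad\cO_i:=\{\iota>i\}.
$$
The Gromov product $\iota$ is $1$-Lipschitz, and $\iota(y_i)=i$. By hyperbolicity, $y_i$ is within bounded distance of $[z,w]$ when $i\leq\iota(w)$. Also, $y_{\iota(w)}$ is within bounded distance of $[w,y_i]$ when $i\geq\iota(w)$.

The next lemma is a version of the H\"older continuity of the Martin kernel, compare \cite{AS,GL}. We include a proof.

\begin{lem}\label{l.holder}
There is $\kappa'>0$ such that for all $i\geq2$, the oscillation of $\Lambda(w):=G(z,w)/G(z',w)$ on $\cO_i$ is at most $Ce^{-\kappa'i}$.
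\end{lem}
\begin{proof}
By Harnack's inequality, $\Lambda\asymp1$ outside $B(z,2)$, hence on $\cO_2$. So it is enough to find $T>2$ and $c>0$ such that the oscillation on $\cO_{i+2T}$ is at most $1-c$ times the oscillation on $\cO_i$. We may assume that $\cO_{i+2T}\neq\varnothing$. Let $b:=y_{i+T}$, and let
$$
k(w):=\frac{G(z',b)\,G(b,w)}{G(z',w)}.
$$
By \eqref{e.ancona}, $k\geq c_1$ on $\cO_{i+2T}$, where $c_1>0$ does not depend on $T$. By \eqref{e.ancona} and \eqref{e.green}, on $\partial\cO_i$ we have $k\leq CP_s(y_i,b)^2\leq Ce^{-2\kappa T}$. Fix $T$ so that this is at most $c_1/2$. The function
$$
\psi(w):=G(b,w)-\frac{c_1}2\,\frac{G(z',w)}{G(z',b)}=\Bigl(k(w)-\frac{c_1}2\Bigr)\frac{G(z',w)}{G(z',b)}
$$
solves $\cL\psi=0$ on $\cO_i\setminus\{b\}$. It is non-positive on $\partial\cO_i$, and at most $C$ on $\partial B(b,1)$.

Let $h$ be a linear combination of $G(z,\cdot)$ and $G(z',\cdot)$ which is non-negative on $\cO_i$. By Harnack's inequality, $h\geq ch(b)\psi$ on the boundary of $\cO_i\setminus\overline B(b,1)$. The function $h-ch(b)\psi$ is bounded below by a negative multiple of the potential $G(b,\cdot)$. So the maximum principle in (A5) gives $h\geq ch(b)\psi$ throughout this set. In particular,
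$$
\frac{h(w)}{G(z',w)}\geq c'\frac{h(b)}{G(z',b)}\qquad(w\in\cO_{i+2T}).
$$
Apply this with $h/G(z',\cdot)$ equal to $\Lambda-\inf_{\cO_i}\Lambda$, and then to $\sup_{\cO_i}\Lambda-\Lambda$. Adding the two resulting bounds shows that the oscillation drops by the factor $1-c'$.
\end{proof}

\subsection{Proof of Proposition \ref{p.variance}}
Let $\phi:=\phi_{p_0}$, and define
$$
f_0:=G\phi,\qquad f_1:=Gf_0,\qquad f_2:=Gf_1,\qquad\tau:=f_1/f_0.
$$
By the resolvent identity, $\partial_\lambda f_0=-f_1$ and $\partial_\lambda^2f_0=2f_2$. By \eqref{e.green} and the Cauchy--Schwarz inequality, $f_1\leq C$. Since $f_0\asymp1$ on $B(p_0,5)$, we have $\tau\leq C$ there.

\smallskip\noindent
{\em Step 1: $|\tau(z)-\tau(z')|\leq C$ whenever $d_M(z,z')\leq1$.}

We may assume that $d_M(z,p_0)\geq4$. We have
$$
\tau(z)-\tau(z')=\int_M\Bigl[\Lambda(w)-\frac{f_0(z)}{f_0(z')}\Bigr]\frac{G(z',w)f_0(w)}{f_0(z)}\,dw.
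$$
The ball $B(z,2)$ contributes $O(1)$, because $G(z,\cdot)$ and $G(z',\cdot)$ have bounded integrals there, and $f_0\asymp f_0(z)$ there.

The ratio $f_0(z)/f_0(z')$ is a weighted average of $\Lambda$ over $\supp\phi$. On this set $\iota\geq d_M(z,p_0)-1=\max\iota-1$. By Lemma \ref{l.holder}, the bracket is $O(e^{-\kappa'\iota(w)})$ outside $B(z,2)$. If $w\notin B(z,2)$ and $i\leq\iota(w)<i+1$, then \eqref{e.ancona} gives
$$
\frac{G(z',w)f_0(w)}{f_0(z)}\asymp\frac{P_s(z,w)P_s(w,p_0)}{P_s(z,p_0)}\asymp P_s(y_i,w)^2.
$$
By \eqref{e.green}, the rest of the integral is at most $C\sum_{i\geq0}e^{-\kappa'i}$.

\smallskip\noindent
{\em Step 2: $|\nabla\tau|\leq C$, and so $\tau\leq C(1+d_M(\cdot,p_0))$.}

Fix $z$ and let $h:=f_1-\tau(z)f_0$. On $B(z,1)$ we have $h=O(f_0(z))$, by Step 1. On the same ball $\cL h=f_0-\tau(z)\phi=O(f_0(z))$. The interior gradient estimate gives $f_0(z)|\nabla\tau(z)|=|\nabla h(z)|\leq Cf_0(z)$.

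\smallskip\noindent
{\em Step 3: $\partial_s^2\log f_0\leq C(1+d_M(\cdot,p_0))$.}

From $\cL f_0=\phi$ and $\cL(\tau f_0)=f_0$ one calculates
$$
\cL(\tau^2f_0)=2f_1-\tau^2\phi-2f_0|\nabla\tau|^2\geq2f_1-Cf_0.
$$
So $\tau^2f_0+Cf_1$ is a positive function whose image under $\cL$ is at least $2f_1$. It therefore dominates the potential $G(2f_1)=2f_2$. This means that
$$
\partial_\lambda^2\log f_0=2f_2/f_0-\tau^2\leq C\tau.
$$
Finally, $\partial_s^2\log f_0=(2s-n+1)^2\,\partial_\lambda^2\log f_0-2\tau$.

\smallskip\noindent
{\em Step 4: Conclusion.}

Let $\theta:=c(1+d_M(p,p_0))^{-1/2}$, with $c$ so small that $s\pm\theta$ stay in a compact subinterval of $(\delta,\infty)$. Apply Step 3 on that interval. Since $f_0\asymp P_s(\cdot,p_0)$, we get
$$
P_{s-\theta}(p,p_0)\,P_{s+\theta}(p,p_0)\leq CP_s(p,p_0)^2.
$$
For the length $\ell$ of a random arc, this says that $\E e^{\theta(\ell-L_s(p))}\cdot\E e^{-\theta(\ell-L_s(p))}\leq C$. Each factor is at least $1$ by Jensen's inequality, so each is at most $C$. Since $u^2\leq e^u+e^{-u}$ for all real $u$, we obtain $\theta^2V_s(p)\leq C$.\qed

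\section{Characterization of Generic Points and Consequences}\label{s.final}
We continue to assume that $M$ is Gromov hyperbolic. By \eqref{e.mean} and \eqref{e.green}, for $s$ in a compact interval $I\subset(\delta,\infty)$,
\begin{equation}\label{e.L}
d_M(p,p_0)\leq L_s(p)\leq C(1+d_M(p,p_0)).
\end{equation}

\begin{lem}\label{l.subseq}
Suppose $t_k\to\infty$, $s(t_k)\to s\in(\delta,\infty)$, and $p_{t_k}\to\zeta\in M\cup\partial M$. Then $\zeta\in\partial M$ and $\mu_{t_k}\Rightarrow m_{s,\zeta}$. Moreover $\mu_{t_k}(f)\asymp Z_{t_k}$ for every non-negative $f\in C_c(X)$ other than zero.
\end{lem}
\begin{proof}
By \eqref{e.L}, $d_M(p_{t_k},p_0)\asymp t_k$, so $\zeta\in\partial M$. By Proposition \ref{p.variance}, the variance hypothesis of Theorem \ref{t.general}(3) holds.

Fix $q$, and let $y$ be a point far out on a geodesic ray from $p_0$ to $\zeta$. For large $k$, the distances from $y$ to $[p_0,p_{t_k}]$ and to $[q,p_{t_k}]$ are bounded in terms of the hyperbolicity constant. By \eqref{e.ancona} and the continuity of $P_s$ in $s$,
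$$
\overline F(q)\leq C\frac{P_s(y,q)}{P_s(y,p_0)}\leq C'\frac{G(y,q)}{G(y,p_0)},
$$
where $G$ is the Green function with parameter $s$. Letting $y\to\zeta$ gives $\overline F\leq C'F_{s,\zeta}$. By Theorem \ref{t.general}(3), $\{\mu_{t_k}/Z_{t_k}\}$ is precompact and all its limit points are positive multiples of $m_{s,\zeta}$. This measure has full support, and the lemma follows.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{t.historical}, and of (a)$\boldsymbol\Leftrightarrow$(b) in Theorem \ref{t.main}.}
Every sequence $t_k\to\infty$ has a subsequence along which $(s(t_k),p_{t_k})$ converges in the compact space $[\delta,\infty]\times(M\cup\partial M)$, say to $(s,\zeta)$. There are three cases:
\begin{itemize}
\item If $\delta<s<\infty$, then $\mu_{t_k}\Rightarrow m_{s,\zeta}$, by Lemma \ref{l.subseq}.
\item If $s=\delta$, then subsequential limits exist and all have exponent $\delta$, by Theorem \ref{t.general}(1).
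\item If $s=\infty$, then there is no subsequential limit, by Theorem \ref{t.general}(2).
\end{itemize}
Measures with different exponents are not proportional, by \eqref{e.mF}. Neither are $m_{s,\zeta}$ and $m_{s,\zeta'}$ for $\zeta\neq\zeta'$, by (A5). This gives (a)$\Leftrightarrow$(b) and Theorem \ref{t.historical}(1),(2). Part (3) follows from (b) and Lemma \ref{l.subseq}.\qed

\medskip\noindent
{\bf Proof of (b)$\boldsymbol\Leftrightarrow$(c) in Theorem \ref{t.main}.}
Let $I\subset(\delta,\infty)$ be a compact interval with $s$ in its interior. We claim that
\begin{equation}\label{e.logL}
-\partial_\sigma\log L_\sigma(p)=\frac{V_\sigma(p)}{L_\sigma(p)}\asymp1\qquad(\sigma\in I,\ d_M(p,p_0)\text{ large}).
\end{equation}
The upper bound follows from Proposition \ref{p.variance} and \eqref{e.L}. For the lower bound, apply Proposition \ref{p.local}(1) with parameter $\sigma$ and $t=L_\sigma(p)$. Removing the restriction to $\Omega$ only lowers the probabilities of the intervals involved. So for small $c$, a random arc satisfies $|\ell-t|\leq c\sqrt t$ with probability at most $\frac12$. Hence $V_\sigma(p)\geq c^2t/2$.

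Under either (b) or (c), $d_M(p_t,p_0)\to\infty$. If $s(t)\to s$, then \eqref{e.logL} gives $|\log(L_s(p_t)/t)|\leq C|s-s(t)|\to0$. Conversely, suppose $L_s(p_t)/t\to1$. Then for each small $\eps>0$, \eqref{e.logL} gives $L_{s+\eps}(p_t)<t<L_{s-\eps}(p_t)$ for large $t$. So $s(t)\to s$.\qed

\medskip\noindent
{\bf Proof of Corollary \ref{c.3mfd}.}
By (A6), the $3$-manifolds in the statement satisfy \eqref{e.pinched} and are quasi-isometric to finite unions of rays. So it is enough to treat the general case.

Such an $M$ is Gromov hyperbolic, and $\partial M$ is its set of ends. Balls of radius $r\geq1$ have volume at most $Cr$, in $M$ and in the quotient by any geometric limit. So the bottom of the spectrum of $M$ is zero, and $\delta=n-1$ by (A2). These manifolds are all recurrent \cite{CY}, so their positive harmonic functions are constant. By Theorems \ref{t.main} and \ref{t.historical}, it only remains to show that
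$$
s(t)\to n-1\iff d_M(p_0,p_t)=o(t).
$$
The implication ($\Leftarrow$) follows from \eqref{e.L}.

For ($\Rightarrow$), fix a small $\eps>0$ and let $\sigma':=n-1+16\eps^2$. The corresponding eigenvalue is at least $16\eps^2$. Let $\varrho$ be a bounded truncation of $d_M(\cdot,p_0)$. Following Agmon, multiply $\cL f_0=\phi$ by $e^{4\eps\varrho}f_0$ and integrate. This gives $12\eps^2\int e^{4\eps\varrho}f_0^2\leq\int e^{4\eps\varrho}f_0\phi$. Therefore
$$
P_{\sigma'}(p,p_0)\leq C(\eps)e^{-2\eps d_M(p,p_0)}.
$$

Next we claim that there are $R$ and $\lambda_1>0$ such that every positive solution of $\Delta h=\lambda h$ on a ball $B(z,R)$, with $0\leq\lambda\leq\lambda_1$, satisfies $|\nabla\log h(z)|\leq\eps$. Otherwise, Harnack's inequality and a compactness argument would produce a non-constant positive harmonic function invariant under a geometric limit. Apply the claim to $f_0$. For $\sigma\in(n-1,\sigma')$ close enough to $n-1$, we get
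$$
P_\sigma(p,p_0)\geq c(\eps,\sigma)e^{-\eps d_M(p,p_0)}.
$$
By convexity and the last two displays,
$$
L_\sigma(p)\geq\frac{\log P_\sigma(p,p_0)-\log P_{\sigma'}(p,p_0)}{\sigma'-\sigma}\geq\frac{d_M(p,p_0)}{16\eps}-C(\eps,\sigma).
$$
If $s(t)\to n-1$, then $L_\sigma(p_t)\leq t$ for large $t$. So $\limsup d_M(p_0,p_t)/t\leq16\eps$, and $\eps$ was arbitrary.\qed

\appendix
\section{Results Quoted from the Literature}

\noindent
{\bf (A1) Measure Classification} \cite[Corollary 1.4 and the paragraph following it]{LL}. Let $m$ be an ergodic $U$-invariant Radon measure. Suppose that, for $m$-a.e.\ frame, the conjugates of $\Gamma$ seen along its geodesic ray accumulate on a Zariski dense subgroup. Then $m$ is given by the formula of \S\ref{ss.setup} for a $\Gamma$-conformal measure $\nu$ of some dimension $s$.

By \S\ref{ss.limits}, the hypothesis holds for every frame under \eqref{e.pinched}. Theorem \ref{t.measures} follows from this, (A2), and the ergodic decomposition.

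\medskip\noindent
{\bf (A2) Conformal Measures and the Spectrum} \cite{Su79,Su87}. Let $\Gamma$ be non-elementary. Every $\Gamma$-conformal measure has dimension at least $\delta$. For $s\geq\frac{n-1}2$, the Poisson integral is a bijection from the conformal measures of dimension $s$ to the eigenfunctions with exponent $s$. If $\delta\geq\frac{n-1}2$, then the bottom of the $L^2$-spectrum of $-\Delta$ is $\delta(n-1-\delta)$.

\medskip\noindent
{\bf (A3) Orbit Growth} \cite{Ro}. For non-elementary $\Gamma$, $\frac1r\log\#(\Gamma q\cap B(q,r))\to\delta$ as $r\to\infty$.

\medskip\noindent
{\bf (A4) Strong Hyperbolicity} \cite{NS}. Any four points of $\HH$ satisfy
$$
e^{\frac12[d(y_1,y_2)+d(y_3,y_4)]}\leq e^{\frac12[d(y_1,y_3)+d(y_2,y_4)]}+e^{\frac12[d(y_1,y_4)+d(y_2,y_3)]}.
$$

\medskip\noindent
{\bf (A5) Ancona's Theorem} \cite{An87}, \cite[Chapter V]{An90}; see \cite{KL} for the dependence of the constants. Let $M$ be a complete Gromov hyperbolic Riemannian manifold with bounded curvature and injectivity radius bounded below. Suppose $\cL=\lambda-\Delta\geq\eps>0$ on $L^2(M)$, and let $G$ be its Green function.

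If $z$ lies on a minimizing geodesic from $p$ to $q$, at distance at least $1$ from both, then $G(p,q)\asymp G(p,z)G(z,q)$. The constants depend only on $M$, $\eps$ and an upper bound for $|\lambda|$. As $y\to\zeta\in\partial M$, the function $G(\cdot,y)/G(p_0,y)$ converges. The limits are distinct for distinct $\zeta$, and they are exactly the minimal positive solutions of $\cL F=0$ with $F(p_0)=1$.

We also use the global maximum principle, see \cite[\S2.3]{KL}. If $h$ is an $\cL$-supersolution on an open set, is non-negative on its boundary, and is bounded below by minus a potential, then $h\geq0$ on the set.

\medskip\noindent
{\bf (A6) Ends of $3$-Manifolds.} Let $M$ be a hyperbolic $3$-manifold as in Corollary \ref{c.3mfd}. By the tameness theorem \cite{Ag,CG} and by \cite{Ca93}, $M$ has finitely many ends and they are all simply degenerate. By the filling theorem \cite{Ca96}, the injectivity radius is bounded above, and every point far out in an end lies on a simplicial hyperbolic surface which separates that end from a compact core. These surfaces have bounded diameter, because the injectivity radius is bounded below.

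A geodesic ray exiting the end must cross each of these surfaces. So each end lies within bounded distance of a minimizing ray, and $M$ is quasi-isometric to a finite union of rays with a common origin.

\end{document}
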